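\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newcommand{\sO}{\mathcal{O}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\singu}{\mathrm{sing}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{notation}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{thm}

\title[The Lipman--Zariski conjecture and purity]{An optimal version of the Lipman--Zariski conjecture and purity for the extension of differential forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A normal complex space with locally free tangent sheaf is smooth if it has a log resolution with discrepancies at least $-4$. The recently announced counterexample to the Lipman--Zariski conjecture has discrepancy $-5$. We also show that every component of the locus where a reflexive $p$-form fails to extend to a resolution has codimension at most $p+1$, and at most $p$ if the form is closed. Consequently, a normal variety with a symplectic form on its smooth locus has symplectic, hence rational, singularities as soon as this is true in codimension two.
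\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

According to the Lipman--Zariski conjecture~\cite{Lip65}, the tangent sheaf of a singular complex variety is never locally free. This is known for log canonical singularities, that is, for discrepancies $\geq -1$~\cite{Dru14,GK14}. On the other hand, a recent preprint~\cite{OAI26} constructs a singular normal surface with free tangent sheaf, resolved by one smooth curve of discrepancy $-5$. We prove the conjecture in the entire range in between.

\begin{thm}[Optimal version of the Lipman--Zariski conjecture]\label{thm-main}
Let $X$ be a normal complex space with locally free tangent sheaf. Suppose that there is a strong resolution $\pi:Y\to X$, with $K_Y=\pi^*K_X+\sum a_iE_i$, such that $a_i\geq -4$ whenever $\pi(E_i)$ has codimension two. Then $X$ is smooth.
\end{thm}

Products of the surface of~\cite{OAI26} with affine spaces show that $-4$ cannot be replaced by $-5$ in any dimension $\geq 2$. None of our proofs depends on that preprint.

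The conjecture is closely tied to the question of which differential forms extend to a resolution. J\"order~\cite[Prop.~1.2]{Jor14} proved that closed $1$-forms always do, and noted that closed $p$-forms with $p\geq 2$ are obstructed by singularities of dimension $p$. Our second theorem says that no further obstruction arises in higher codimension, however bad the singularities are. For a reflexive form $\alpha$, let $Z(\alpha)\subset X$ be the set of points over which $\alpha$ does not extend holomorphically to a resolution. Let $Z_{\log}(\alpha)$ be the set of points over which it does not extend with logarithmic poles.

\begin{thm}[Purity for the extension of forms]\label{thm-purity}
Let $X$ be a normal complex space of pure dimension $n$, and let $\alpha$ be a holomorphic $p$-form on $X_\sm$.
\begin{enumerate}
\item\label{it-all} Every irreducible component of $Z(\alpha)$ has codimension at most $p+1$.
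\item\label{it-closed} Every irreducible component of $Z(\alpha)$ that is not contained in $Z(d\alpha)$ has codimension at most $p$. If $d\alpha=0$, this applies to all components.
\end{enumerate}
Both statements also hold with $Z_{\log}$ in place of $Z$.
\end{thm}

The bounds are attained. On the cone over a smooth hypersurface of degree $c+2$ in $\bP^c$, $c\geq2$, the residue $c$-form and its contraction with the Euler field have weight $-1$. So neither extends over the vertex, even with logarithmic poles.

\begin{cor}[Extension can be tested in low codimension]\label{cor-rational}
Let $X$ be a normal complex space with rational singularities outside an analytic subset of codimension $>k$. Then all reflexive forms of degree $<k$, and all closed reflexive forms of degree $k$, extend to any resolution.
\end{cor}

For closed $2$-forms we obtain a criterion for symplectic singularities in the sense of Beauville~\cite{Bea00} that involves only transversal surfaces.

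\begin{thm}[Symplectic singularities are detected in codimension two]\label{thm-symplectic}
Let $X$ be a normal complex algebraic variety with a symplectic form on $X_\sm$.
\begin{enumerate}
\item\label{it-s1} The non-canonical locus and the non-log-canonical locus of $X$ are each empty or of pure codimension two.
\item\label{it-s2} If $X$ is canonical in codimension two, i.e., its general transversal surface singularities are Du Val, then $X$ has symplectic singularities. In particular, its singularities are rational and Gorenstein.
\item\label{it-s3} In any case, every irreducible component of $X_\singu$ has even codimension.
\end{enumerate}
\end{thm}

\begin{notation}\label{not-general}
A resolution $\pi:Y\to X$ of a normal complex space is called \emph{strong} if it is an isomorphism over $X_\sm$ and $E=\pi^{-1}(X_\singu)_{\mathrm{red}}$ is a simple normal crossings divisor. The functorial resolution~\cite[Thm.~3.45]{Kol07} is strong, and locally on $X$ it is a finite composition of blow-ups. Since it is equivariant under local flows, vector fields on $X$ lift to sections of $T_Y(-\log E)$, cf.~\cite[Cor.~4.7]{GKK10}.

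A \emph{reflexive} $p$-form is a holomorphic $p$-form on $X_\sm$. These are the sections of a coherent sheaf $\Omega_X^{[p]}$. We use the same letter for a reflexive form and for its pull-back to $Y$, which is meromorphic. The sets $Z(\alpha)$ and $Z_{\log}(\alpha)$ are the supports of the classes of $\alpha$ in the coherent sheaves
\[
\Omega_X^{[p]}/\pi_*\Omega^p_Y\qquad\text{and}\qquad \Omega_X^{[p]}/\pi_*\Omega^p_Y(\log E).
\]
They are analytic subsets of $X_\singu$, independent of the strong resolution.
\end{notation}

\subsection*{Previous results}
Besides the log canonical case, which followed the klt case~\cite{GKKP11}, the conjecture holds for graded rings~\cite{Hoc77}, for complete intersections~\cite{Kae11}, for surface singularities of small genus~\cite{BG20}, and for commuting frames~\cite{Jor14}. The passage from extension of $1$-forms to smoothness is due to van Straten and Steenbrink~\cite[(1.6)]{SvS85}. The forms occurring in Theorem~\ref{thm-main} need not extend, and we control their poles by means of the Lie bracket. Negativity arguments similar to Lemma~\ref{lem-polar} are used by Corr\^ea~\cite{Cor26} to show that frame fields on a singular surface are dicritical.

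For isolated singularities, the holomorphic case of Theorem~\ref{thm-purity} is contained in~\cite{SvS85}. Flenner~\cite{Fle88} proved that $p$-forms extend if the \emph{whole singular locus} has codimension at least $p+2$. For Du Bois singularities this was improved by one in~\cite{Par23,Tig23}. Theorem~\ref{thm-purity} contains Flenner's theorem and, since $X_\singu$ has codimension at least two, J\"order's extension theorem. Kebekus and Schnell~\cite{KS21} proved, with mixed Hodge modules, that all forms extend if those of top degree do. Proposition~\ref{prop-criterion} below is a refinement of their extension criterion. We prove it by one integration by parts. The idea comes from the estimates of Donnelly--Fefferman~\cite{DF83} and Demailly~\cite{Dem02}, and from Harvey's extension theorem for closed positive currents~\cite{Har74}.

The conclusion of Theorem~\ref{thm-symplectic}(\ref{it-s2}) was known if $X_\singu$ has codimension at least four~\cite{Fle88}, or if $X$ is already known to have rational singularities~\cite{Nam01}. Kaledin~\cite{Kal06} pointed out that the available extension theorems do not apply to varieties that are only known to be symplectic in codimension two.

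\section{Extension of differential forms}

The questions in this section are local, so we may work in the following setting.

\begin{notation}\label{not-psi}
Let $X$ be a normal analytic subspace of pure dimension $n$ of a small ball in $\bC^N$, with coordinates $x_1,\dots,x_N$ and $0\in X$. Let $\pi:Y\to X$ be the functorial resolution. As $\pi$ is a composition of blow-ups, there is an effective divisor $G$ with support $E$ such that $\sO_Y(-G)$ is $\pi$-very ample. After shrinking $X$, there are functions $g_0,\dots,g_r$ on $X$ that generate $\sO_Y(-G)$ and embed $Y$ into $X\times\bP^r$. Set
\[
\psi=\log\sum_k|g_k|^2+\sum_k|x_k|^2 .
\]
The form $i\partial\bar\partial\psi$ on $Y\setminus E$ extends to a K\"ahler form $\omega$ on $Y$. In local coordinates with $E=\{t_1\cdots t_l=0\}$ we have
\begin{equation}\label{eqn-psi}
\psi=\sum_{j=1}^l c_j\log|t_j|^2+\text{(smooth function)},\qquad c_j>0 .
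\end{equation}
On $(k,0)$-forms we use the positive definite Hermitian product defined by
\[
\langle a,b\rangle\,\omega^n=i^{k^2}a\wedge\bar b\wedge\omega^{n-k}.
\]
All integrals of functions are taken over $Y\setminus E$ with respect to $\omega^n$.
\end{notation}

\begin{lem}\label{lem-stokes}
Let $\beta$ be a holomorphic $q$-form on $Y\setminus E$, with $q<n$. Let $\chi\geq0$ be a smooth function with compact support on $Y$, and put $\tau=|2\,\partial\chi\wedge\beta+\chi\,d\beta|$. Let $h:\bR\to[0,\infty)$ be continuous, piecewise smooth, non-decreasing and zero near $-\infty$. Then
\begin{equation}\label{eqn-basic}
\int\chi^2h(\psi)\,|\beta|^2+\int\chi^2h'(\psi)\,|\partial\psi\wedge\beta|^2\;\leq\;\int\chi\,h(\psi)\,\tau\,|\partial\psi\wedge\beta| ,
\end{equation}
and all three integrals are finite.
\end{lem}

\begin{proof}
By~(\ref{eqn-psi}), the integrands have compact support in $Y\setminus E$. So does the Lipschitz form
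\[
\Phi=i^{(q+1)^2}\,h(\psi)\,\chi^2\beta\wedge\overline{\partial\psi\wedge\beta}\wedge\omega^{n-q-1}.
\]
It has type $(n-1,n)$, so $d\Phi=\partial\Phi$. We have $\partial(\overline{\partial\psi\wedge\beta})=-i\,\omega\wedge\bar\beta$ and $i^{(q+1)^2}(-1)^q(-i)=i^{q^2}$. Therefore
\[
d\Phi=\Bigl(\chi^2h'(\psi)\,|\partial\psi\wedge\beta|^2+h(\psi)\,\bigl\langle\partial(\chi^2\beta),\partial\psi\wedge\beta\bigr\rangle+\chi^2h(\psi)\,|\beta|^2\Bigr)\,\omega^n .
\]
The claim follows from Stokes' theorem and $|\partial(\chi^2\beta)|=\chi\tau$.
\end{proof}

\begin{prop}[Extension criterion]\label{prop-criterion}
Let $Z_*$ stand for either $Z$ or $Z_{\log}$. Let $\beta$ be a reflexive $q$-form on $X$, with $q<n$, and let $z=(z_1,\dots,z_d):X\to\bC^d$ be holomorphic, with $d\geq 0$ and $z(0)=0$. Assume that
\begin{enumerate}
\item $Z_*(\beta)\cap z^{-1}(0)\subset\{0\}$, and
\item the sets $Z_*(d\beta)$ and $Z_*(dz_j\wedge\beta)$, $1\leq j\leq d$, are empty.
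\end{enumerate}
Then $0\notin Z_*(\beta)$.
\end{prop}

\begin{proof}
\textsl{The cut-off function.} Let $\chi_1\geq 0$ be smooth with compact support in the ambient ball, and equal to $1$ near $0$. The compact set $z(Z_*(\beta)\cap\supp d\chi_1)$ does not contain $0$. Choose a smooth function $\chi_2\geq0$ on $\bC^d$ that equals $1$ near $0$ and whose support misses this set. Let $\chi$ be the pull-back of $\chi_1\cdot(\chi_2\circ z)$ to $Y$. Then
\[
\partial\chi\wedge\beta=(\chi_2\circ z)\,\partial\chi_1\wedge\beta+\chi_1\sum_j\Bigl(\frac{\partial\chi_2}{\partial z_j}\circ z\Bigr)\,dz_j\wedge\beta .
\]
The first summand has compact support disjoint from $\pi^{-1}(Z_*(\beta))$. Hence the function $\tau$ of Lemma~\ref{lem-stokes} is bounded if $Z_*=Z$, and is locally $O(|t_1\cdots t_l|^{-1})$ if $Z_*=Z_{\log}$. In both cases it has compact support in $Y$.

\medskip
\textsl{The logarithmic case.} For $\varepsilon,\delta>0$ take $h(s)=\max(e^{\varepsilon s}-\delta,0)$. Where $h(\psi)>0$, we have $h(\psi)\leq e^{\varepsilon\psi}$ and $h'(\psi)=\varepsilon e^{\varepsilon\psi}$, so that
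\[
\chi\,h(\psi)\,\tau\,|\partial\psi\wedge\beta|\leq\chi^2h'(\psi)\,|\partial\psi\wedge\beta|^2+\frac{1}{4\varepsilon}\,e^{\varepsilon\psi}\tau^2 .
\]
Insert this in~(\ref{eqn-basic}), cancel the common term, and let $\delta\to0$. By monotone convergence,
\[
\int\chi^2e^{\varepsilon\psi}|\beta|^2\leq\frac1{4\varepsilon}\int e^{\varepsilon\psi}\tau^2 .
\]
The right hand side is finite by~(\ref{eqn-psi}). Since $\varepsilon$ is arbitrarily small, the coefficients of $\beta$ have at most simple poles along $E$ over a neighbourhood of $0$. The same is true of $d\beta$, so $\beta$ is logarithmic there.

\medskip
\textsl{The holomorphic case.} The assumptions for $Z$ imply those for $Z_{\log}$. By the previous case we may shrink $X$, before choosing $\chi$, so that $\beta$ is logarithmic on all of $Y$. By~(\ref{eqn-psi}), the form $\partial\psi$ is locally the sum of a logarithmic form and a smooth form. Products of logarithmic forms are logarithmic. So $|\partial\psi\wedge\beta|$ is locally $O(|t_1\cdots t_l|^{-1})$, and in particular locally integrable on $Y$. Apply~(\ref{eqn-basic}) with $h(s)=\min(1,\max(s+M,0))$ and let $M\to\infty$. This gives
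\[
\int\chi^2|\beta|^2\leq\int\chi\,\tau\,|\partial\psi\wedge\beta|<\infty .
\]
A meromorphic form with square integrable coefficients is holomorphic. Hence $0\notin Z(\beta)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-purity}]
We first show that
\begin{equation}\label{eqn-dim}
\dim_xZ_*(\alpha)\geq n-p\qquad\text{for all }x\in Z_*(\alpha)\setminus Z_*(d\alpha).
\end{equation}
Suppose that $d:=\dim_xZ_*(\alpha)\leq n-p-1$ at such a point, say $x=0$. After shrinking $X$, the set $Z_*(d\alpha)$ is empty, and there are functions $z_1,\dots,z_d$ whose only common zero on $Z_*(\alpha)$ is $0$. For $I\subset\{1,\dots,d\}$ put $\beta_I=dz_I\wedge\alpha$. This form has degree at most $p+d<n$, and satisfies $Z_*(\beta_I)\subset Z_*(\alpha)$ and $Z_*(d\beta_I)=\emptyset$. Moreover, $dz_j\wedge\beta_I$ is zero for $j\in I$, and equals $\pm\beta_{I\cup\{j\}}$ otherwise. By descending induction on $|I|$, shrinking $X$ at each step, Proposition~\ref{prop-criterion} gives $0\notin Z_*(\beta_I)$ for all $I$. For $I=\emptyset$ this is a contradiction.

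Applying~(\ref{eqn-dim}) at a general point of a component proves Item~(\ref{it-closed}). Applied to the closed form $d\alpha$, it shows that $Z_*(d\alpha)$ has dimension at least $n-p-1$ at each of its points. Since $Z_*(d\alpha)\subset Z_*(\alpha)$, the set $Z_*(\alpha)$ has dimension at least $n-p-1$ everywhere. This is Item~(\ref{it-all}).
\end{proof}

\begin{rem}\label{rem-KS}
For $z=(x_1,\dots,x_N)$, the first assumption of Proposition~\ref{prop-criterion} always holds. Descending induction on the degree then recovers the following theorem of Kebekus and Schnell~\cite{KS21}. If all germs of reflexive $n$-forms at a point extend holomorphically, respectively with logarithmic poles, then so do the germs of every degree.
\end{rem}

\begin{proof}[Proof of Corollary~\ref{cor-rational}]
Forms of top degree extend over rational singularities. By Remark~\ref{rem-KS}, the set $Z(\alpha)$ has codimension $>k$ for every reflexive form $\alpha$. For the forms in question, Theorem~\ref{thm-purity} forces it to be empty.
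\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-symplectic}]
Let $\sigma$ be the symplectic form and $\dim X=2m$. Then $\sigma^m$ generates $\Omega_X^{[2m]}$. So $K_X$ is Cartier, $Z(\sigma^m)$ is the non-canonical locus, and $Z_{\log}(\sigma^m)$ is the non-log-canonical locus. Clearly $Z_*(\sigma^m)\subset Z_*(\sigma)$, and Remark~\ref{rem-KS} gives the opposite inclusion. The components of $Z_*(\sigma)$ have codimension at most two by Theorem~\ref{thm-purity}, and at least two by normality. This proves Item~(\ref{it-s1}).

In the situation of Item~(\ref{it-s2}) we get $Z(\sigma)=\emptyset$, which is the definition of symplectic singularities. Canonical singularities are rational~\cite{Elk81}, hence Cohen--Macaulay. As $K_X$ is Cartier, $X$ is Gorenstein.

Finally, near a general point of a component of $X_\singu$ of codimension at least three, $X$ has symplectic singularities by Item~(\ref{it-s2}). The strata of the singular locus of such a variety are symplectic, hence of even dimension~\cite[Thm.~2.3]{Kal06}. This proves Item~(\ref{it-s3}).
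\end{proof}

\section{Proof of Theorem~\ref{thm-main}}

The singular locus will have codimension two, but freeness of $T_X$ does not obviously pass to transversal surfaces. We therefore work with families of surfaces.

\begin{notation}\label{not-family}
Let $B$ be a polydisc with coordinates $z_1,\dots,z_{n-2}$, where $n\geq2$. Let $f:Y\to B$ be a submersion of relative dimension two. Let $E=\sum E_i\neq0$ be a divisor on $Y$, proper over $B$, with relative simple normal crossings. We assume that $E$ and all $E_i$ have connected fibres, and that the fibres $C_i$ of the $E_i$ over any $b\in B$ have negative definite intersection matrix in $Y_b=f^{-1}(b)$.

Put $D_i=(E-E_i)|_{E_i}$. We call $E_i$ \emph{hyperbolic} if $\Omega^1_{E_i/B}(\log D_i)$ has positive degree on $C_i$. Near a general point of $E_i$ we use coordinates $(t,y,z_1,\dots,z_{n-2})$ with $E_i=\{t=0\}$, and write $\xi=t\partial_t$. Orders of zeros and poles of vector fields and of $1$-forms, and the symbol $O(t^k)$, always refer to local frames of $T_Y(-\log E)$ and $\Omega^1_Y(\log E)$.
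\end{notation}

\begin{lem}\label{lem-polar}
Let $\beta_1,\dots,\beta_r$ be meromorphic $1$-forms on $Y$, holomorphic outside $E$. Let $P=\sum p_iE_i$ be their \emph{polar divisor}, i.e., the least effective divisor such that all $\beta_j$ are sections of $\Omega^1_Y(\log E)(P)$.
\begin{enumerate}
\item\label{it-P0} If $P=0$, then all $\beta_j$ are holomorphic on $Y$.
\item\label{it-P1} If $P\neq0$, then there is a hyperbolic component $E_i$ with $p_i>0$, along which $\beta_j(\xi)=O(t^{1-p_i})$ for all $j$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $P=0$. The residue of $\beta_j$ along $E_i$ is a constant $r_i$ on the fibre $C_i\subset Y_b$. The residue sequence on $Y_b$ gives $\sum_ir_i\,c_1(C_i)=0$ in $H^1(Y_b,\Omega^1_{Y_b})$. Hence $\sum_i r_i\,C_i\cdot C_k=0$ for all $k$, and all $r_i$ vanish. As $b$ is arbitrary, $\beta_j$ is holomorphic.

Let $P\neq0$. By negative definiteness there is an index $i$ with $p_i>0$ and $P\cdot C_i<0$. The bundle $\Omega^1_Y(\log E)|_{E_i}$ has a filtration with successive quotients
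\begin{equation}\label{eqn-filtration}
f^*\Omega^1_B|_{E_i},\qquad\Omega^1_{E_i/B}(\log D_i),\qquad\sO_{E_i},
\end{equation}
the map onto the last one being contraction with $\xi$. After twisting by $P$, the first and last quotients have no non-zero sections. For the last quotient this says that $\beta_j(\xi)=O(t^{1-p_i})$. Some $\beta_j$ has non-zero restriction to $E_i$ as a section of $\Omega^1_Y(\log E)(P)$. So the twisted middle quotient has a non-zero section, and $E_i$ is hyperbolic.
\end{proof}

\begin{prop}\label{prop-four}
In the setting of Notation~\ref{not-family}, let $v_1,\dots,v_n$ be sections of $T_Y(-\log E)$ that form a frame on $Y\setminus E$. Let $W=\sum w_iE_i$ be the zero divisor of the section $v_1\wedge\dots\wedge v_n$ of $\det T_Y(-\log E)$. Then $w_i\geq4$ for some $i$.
\end{prop}

\begin{proof}
We use induction on $n$. We may shrink $B$, and replace $Y$ by a neighbourhood of $E$. Holomorphic functions on $Y$ are constant on the fibres of $E\to B$. So a function that does not vanish identically on $E$ may be assumed to be a unit.

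\medskip
\textsl{Step 1: Reduction and set-up.} Suppose that some $v_j(z_k)$, say $v_1(z_1)$, does not vanish identically on $E$, and make it a unit. The fields $v_j-\frac{v_j(z_1)}{v_1(z_1)}v_1$, $j\geq2$, are tangent to the level sets of $z_1$. On such a level set they satisfy the assumptions in dimension $n-1$, with the same numbers $w_i$. By induction we may therefore assume that all $v_j(z_k)$ vanish on $E$. For $n=2$ this is no condition.

If $E_i$ is hyperbolic, the dual of the filtration~(\ref{eqn-filtration}) now shows that along $E_i$
\begin{equation}\label{eqn-radial}
v_j=s_j\xi+O(t)
\end{equation}
for certain functions $s_j$ on $E_i$. In particular, $v_j$ vanishes on $E_i$ as a section of $T_Y$.

Let $\alpha_1,\dots,\alpha_n$ be the dual frame. By Cramer's rule its polar divisor is at most $W$. The form $\nu=\alpha_1\wedge\dots\wedge\alpha_n$ generates $\Omega^n_Y(\log E)(W)$, so it is not holomorphic. By Lemma~\ref{lem-polar}, there is a hyperbolic component, say $E_0$, along which the maximal pole order $p_0$ of the $\alpha_j$ satisfies
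\begin{equation}\label{eqn-E0}
0<p_0\leq w_0\qquad\text{and}\qquad\alpha_j(\xi)=O(t^{1-p_0})\quad\text{for all }j .
\end{equation}

For a logarithmic vector field $v$, define the holomorphic function $\dv v$ by $L_v\nu=(\dv v)\,\nu$, where $L_v$ is the Lie derivative. Along $E_i$ we have $\dv\xi=-w_i+O(t)$. Hence, for $m\geq0$ and $s=s(y,z)$,
\begin{equation}\label{eqn-div}
v=t^ms\,\xi+O(t^{m+1})\quad\Longrightarrow\quad\dv v=(m-w_i)\,t^ms+O(t^{m+1}).
\end{equation}

\medskip
\textsl{Step 2: The functions $\dv v_j$ vanish on $E$.} Otherwise we may assume that $g=\dv v$ is a unit, where $v=v_1$. Consider the meromorphic $1$-forms $\beta$ with $\beta(v)=1$ and polar divisor $P\leq W$. The form $\alpha_1$ is one of them. Choose one with $P$ minimal. If $P=0$, then $\beta$ is holomorphic by Lemma~\ref{lem-polar}. This is impossible, because $v$ vanishes on $E_0$ as a section of $T_Y$.

So $P\neq0$. Let $E_i$ be the component given by Lemma~\ref{lem-polar}(\ref{it-P1}). Then $w_i\geq p_i>0$. By~(\ref{eqn-radial}) and~(\ref{eqn-div}), we have $v=s\xi+O(t)$ with $s=-g|_{E_i}/w_i$. Since $\beta(\xi)=O(t^{1-p_i})$, we find
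\[
L_v\beta=s\,L_\xi\beta+\beta(\xi)\,ds+O(t^{1-p_i})=\frac{p_i\,g}{w_i}\,\beta+O(t^{1-p_i}).
\]
As $v$ is logarithmic, $L_v$ preserves $\Omega^1_Y(\log E)(P)$. Thus
\[
\beta'=\beta-\frac{w_i}{p_i\,g}\,L_v\beta
\]
has polar divisor at most $P-E_i$. But $(L_v\beta)(v)=v(\beta(v))=0$, so $\beta'(v)=1$. This contradicts minimality.

Combining Step~2 with~(\ref{eqn-radial}) and~(\ref{eqn-div}), we obtain
\begin{equation}\label{eqn-vanish}
v_1,\dots,v_n=O(t)\quad\text{along every hyperbolic $E_i$ with $w_i>0$.}
\end{equation}

\medskip
\textsl{Step 3: The case $n\geq3$.} By~(\ref{eqn-vanish}), $w_0\geq n$. If $w_0=n$, then the fields $v_j/t$ form a frame of $T_Y(-\log E)$ at a general point of $E_0$, so $p_0=1$. Then~(\ref{eqn-E0}) yields $\xi=\sum_j\alpha_j(\xi)\,v_j=O(t)$, which is absurd. Hence $w_0\geq n+1\geq4$.

\medskip
\textsl{Step 4: The case $n=2$.} Along $E_i$, the form $\nu$ is a unit times $t^{-w_i}\frac{dt}t\wedge dy$. So for every vector field $v$,
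\begin{equation}\label{eqn-dual}
\iota_v\nu=O(t^{-p}),\ \ (\iota_v\nu)(\xi)=O(t^{1-p})\quad\Longrightarrow\quad v=t^{w_i-p}s\,\xi+O(t^{w_i-p+1}).
\end{equation}
Here $s=s(y)$ is not identically zero if the pole order of $\iota_v\nu$ is exactly $p$. Put
\[
u=[v_1,v_2],\qquad\gamma=\iota_u\nu .
\]
Differentiating $\nu(v_1,v_2)=1$ along $v_1$ and along $v_2$ gives
\begin{equation}\label{eqn-gamma}
\gamma(v_j)=\dv v_j,\qquad j=1,2 .
\end{equation}

We claim that $\gamma$ is not holomorphic. We have $\iota_{v_1}\nu=\alpha_2$ and $\iota_{v_2}\nu=-\alpha_1$. By~(\ref{eqn-E0}) and~(\ref{eqn-dual}), along $E_0$ we can write $v_j=t^m\sigma_j\xi+O(t^{m+1})$, where $m=w_0-p_0$ and $\sigma_1,\sigma_2$ are not both zero. By~(\ref{eqn-div}) and~(\ref{eqn-gamma}),
\[
\gamma(v_j)=-p_0\,t^m\sigma_j+O(t^{m+1}).
\]
If $\gamma$ were holomorphic, then $\gamma(\xi)=O(t)$, and so $\gamma(v_j)=O(t^{m+1})$ for both $j$. As $p_0>0$, this proves the claim.

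By Lemma~\ref{lem-polar}, the polar divisor of $\gamma$ is therefore non-zero, and there is a hyperbolic component $E_i$ along which $\gamma$ has a pole of order $p\geq1$ with $\gamma(\xi)=O(t^{1-p})$. By~(\ref{eqn-dual}),
\begin{equation}\label{eqn-u}
u=t^{w_i-p}s\,\xi+O(t^{w_i-p+1}),\qquad s\not\equiv0 .
\end{equation}
Since $u$ is logarithmic, $w_i\geq p>0$. By~(\ref{eqn-vanish}) we have $v_j=tv_j'$ with $v_j'$ logarithmic. Hence $u=O(t^2)$ and $w_i\geq p+2$.

It remains to exclude $w_i=3$, $p=1$. In that case $v_1'\wedge v_2'$ vanishes to order exactly one along $E_i$. After renumbering, $v_1'$ is non-zero in $T_Y(-\log E)$ at a general point of $E_i$, and $v_2'=\varphi v_1'+O(t)$ there for a holomorphic function $\varphi$. Then
\[
u=[v_1,\varphi v_1+O(t^2)]=t^2\,v_1'(\varphi)\,v_1'+O(t^3).
\]
Comparing with~(\ref{eqn-u}), we get $v_1'(\varphi)\,v_1'=s\xi$ on $E_i$. So $v_1'|_{E_i}$ is a multiple of $\xi=t\partial_t$. But then $v_1'(\varphi)$ vanishes on $E_i$, contradicting $s\not\equiv0$. Thus $w_i\geq4$.
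\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Suppose that $X$ is singular. We may assume that $T_X$ has a basis $v_1,\dots,v_n$, with dual basis $\alpha_1,\dots,\alpha_n$. Denote the given resolution by $Y'\to X$, and the functorial one by $\pi:Y\to X$. The $v_j$ lift to fields tangent to $E$, so they are linearly dependent at every point of $E$. The $\alpha_j$ can therefore not all be holomorphic at such a point, cf.~\cite[(1.6)]{SvS85}. Hence $X_\singu=\bigcup_jZ(\alpha_j)$, and this set has pure codimension two by Theorem~\ref{thm-purity}.

Shrink $X$ around a general point of $X_\singu$. Then $B=X_\singu$ is a polydisc, and there is a holomorphic retraction $X\to B$. By generic smoothness, we may assume that all strata of the exceptional divisors of $Y$ and $Y'$ are submersive over $B$. After shrinking again, $Y$ and $Y'$ are submersive over $B$, and each exceptional component has connected fibres. The fibres of the full exceptional divisors are connected because $X$ is normal. They are negative definite because they are contracted to points~\cite{Gra62}. So $Y\to B$ and $Y'\to B$ are as in Notation~\ref{not-family}. Their fibres over $b\in B$ are resolutions of the same normal surface germ $S_b$, the normalization of the fibre of $X\to B$. Both are good, i.e., their exceptional curves have simple normal crossings.

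Suppose that $Y_b$ is not the minimal good resolution of $S_b$. Then some $C_i$ is a $(-1)$-curve whose contraction gives a good resolution again. The divisor $E_i$ is a $\bP^1$-bundle over $B$ whose normal bundle has degree $-1$ on the fibres. It can thus be blown down onto a submanifold isomorphic to $B$ in a manifold~\cite{FN71}. The map $\pi$ factors through this blow-down. The $v_j$ descend by Hartogs' theorem, and remain tangent to the other exceptional components. Repeating this, we may assume that $Y_b$ is the minimal good resolution. The divisor $E$ does not disappear in the process, since otherwise $\pi$ would become finite, hence an isomorphism, and $X$ would be smooth.

Dividing $\alpha_1\wedge\dots\wedge\alpha_n$ by $dz_1\wedge\dots\wedge dz_{n-2}$ gives a nowhere vanishing $2$-form on the punctured germ $S_b$. On either resolution, the discrepancy of an exceptional divisor is the order of this $2$-form along the corresponding curve over $b$. Since $Y'_b$ dominates the minimal good resolution $Y_b$, every discrepancy $a_i$ on $Y$ also occurs on $Y'$, for a divisor mapping onto $B$. Hence $a_i\geq-4$ for all $i$.

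The form $\alpha_1\wedge\dots\wedge\alpha_n$ generates $\Omega^n_Y(\log E)(W)$, with $W$ as in Proposition~\ref{prop-four}. So $w_i=-a_i-1\leq3$ for all $i$, contradicting that proposition.
\end{proof}

\begin{thebibliography}{GKKP11}

\bibitem[Bea00]{Bea00}
{\sc A.~Beauville}: \emph{Symplectic singularities}, Invent. Math. \textbf{139} (2000), 541--549.

\bibitem[BG20]{BG20}
{\sc H.~Bergner and P.~Graf}: \emph{The Lipman--Zariski conjecture in genus one higher}, Forum Math. Sigma \textbf{8} (2020), e21.

\bibitem[Cor26]{Cor26}
{\sc M.~Corr\^ea}: \emph{Foliations and free tangent sheaves}, arXiv:2611.41117.

\bibitem[Dem02]{Dem02}
{\sc J.-P.~Demailly}: \emph{On the Frobenius integrability of certain holomorphic $p$-forms}, Complex geometry (G\"ottingen, 2000), Springer, 2002, 93--98.

\bibitem[DF83]{DF83}
{\sc H.~Donnelly and C.~Fefferman}: \emph{$L^2$-cohomology and index theorem for the Bergman metric}, Ann. of Math. \textbf{118} (1983), 593--618.

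\bibitem[Dru14]{Dru14}
{\sc S.~Druel}: \emph{The Zariski--Lipman conjecture for log canonical spaces}, Bull. Lond. Math. Soc. \textbf{46} (2014), 827--835.

\bibitem[Elk81]{Elk81}
{\sc R.~Elkik}: \emph{Rationalit\'e des singularit\'es canoniques}, Invent. Math. \textbf{64} (1981), 1--6.

\bibitem[Fle88]{Fle88}
{\sc H.~Flenner}: \emph{Extendability of differential forms on nonisolated singularities}, Invent. Math. \textbf{94} (1988), 317--326.

\bibitem[FN71]{FN71}
{\sc A.~Fujiki and S.~Nakano}: \emph{Supplement to ``On the inverse of monoidal transformation''}, Publ. Res. Inst. Math. Sci. \textbf{7} (1971/72), 637--644.

\bibitem[GK14]{GK14}
{\sc P.~Graf and S.~J.~Kov\'acs}: \emph{An optimal extension theorem for $1$-forms and the Lipman--Zariski conjecture}, Doc. Math. \textbf{19} (2014), 815--830.

\bibitem[Gra62]{Gra62}
{\sc H.~Grauert}: \emph{\"Uber Modifikationen und exzeptionelle analytische Mengen}, Math. Ann. \textbf{146} (1962), 331--368.

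\bibitem[GKK10]{GKK10}
{\sc D.~Greb, S.~Kebekus, and S.~J.~Kov\'acs}: \emph{Extension theorems for differential forms and Bogomolov--Sommese vanishing on log canonical varieties}, Compos. Math. \textbf{146} (2010), 193--219.

\bibitem[GKKP11]{GKKP11}
{\sc D.~Greb, S.~Kebekus, S.~J.~Kov\'acs, and T.~Peternell}: \emph{Differential forms on log canonical spaces}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{114} (2011), 87--169.

\bibitem[Har74]{Har74}
{\sc R.~Harvey}: \emph{Removable singularities for positive currents}, Amer. J. Math. \textbf{96} (1974), 67--78.

\bibitem[Hoc77]{Hoc77}
{\sc M.~Hochster}: \emph{The Zariski--Lipman conjecture in the graded case}, J. Algebra \textbf{47} (1977), 411--424.

\bibitem[J\"or14]{Jor14}
{\sc C.~J\"order}: \emph{A weak version of the Lipman--Zariski conjecture}, Math. Z. \textbf{278} (2014), 893--899; arXiv:1311.5141.

\bibitem[Kal06]{Kal06}
{\sc D.~Kaledin}: \emph{Symplectic singularities from the Poisson point of view}, J. Reine Angew. Math. \textbf{600} (2006), 135--156.

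\bibitem[K\"al11]{Kae11}
{\sc R.~K\"allstr\"om}: \emph{The Zariski--Lipman conjecture for complete intersections}, J. Algebra \textbf{337} (2011), 169--180.

\bibitem[KS21]{KS21}
{\sc S.~Kebekus and C.~Schnell}: \emph{Extending holomorphic forms from the regular locus of a complex space to a resolution of singularities}, J. Amer. Math. Soc. \textbf{34} (2021), 315--368.

\bibitem[Kol07]{Kol07}
{\sc J.~Koll\'ar}: \emph{Lectures on resolution of singularities}, Annals of Mathematics Studies, vol.~166, Princeton University Press, 2007.

\bibitem[Lip65]{Lip65}
{\sc J.~Lipman}: \emph{Free derivation modules on algebraic varieties}, Amer. J. Math. \textbf{87} (1965), 874--898.

\bibitem[Nam01]{Nam01}
{\sc Y.~Namikawa}: \emph{Extension of $2$-forms and symplectic varieties}, J. Reine Angew. Math. \textbf{539} (2001), 123--147.

\bibitem[OAI26]{OAI26}
{\sc OpenAI}: \emph{A singular normal affine surface with free tangent sheaf}, preprint, 23 September 2026, \url{https://github.com/openai/math}.

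\bibitem[Par23]{Par23}
{\sc S.~G.~Park}: \emph{Du Bois complex and extension of forms beyond rational singularities}, arXiv preprint, 2023.

\bibitem[SvS85]{SvS85}
{\sc J.~Steenbrink and D.~van Straten}: \emph{Extendability of holomorphic differential forms near isolated hypersurface singularities}, Abh. Math. Sem. Univ. Hamburg \textbf{55} (1985), 97--110.

\bibitem[Tig23]{Tig23}
{\sc B.~Tighe}: \emph{The holomorphic extension property for $k$-Du Bois singularities}, arXiv preprint, 2023.

\end{thebibliography}

\end{document}
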